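\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}

\title[The temperature profile of the kinetic FPUT-$\beta$ chain]{Kinetic derivation of the temperature profile of the FPUT-$\beta$ chain between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kinetic theory predicts that heat spreads in the infinite Fermi-Pasta-Ulam-Tsingou $\beta$-chain according to a fractional heat equation of order $8/5$. We determine the nonlocal boundary value problem which governs the temperature of a finite chain between two heat baths. For temperature differences that are small independently of the length $L$, the steady state of the nonlinear phonon Boltzmann equation converges as $L\to\infty$ to the solution of a nonlinear fractional system for the temperature and a rescaled chemical potential. This system is not the Dirichlet problem for the fractional heat equation. In linear response we compute the limit of the conductivity divided by $L^{2/5}$ in closed form, and we show that the profile has the complex boundary exponents $4/5\pm i\tau$, where $\sinh\pi\tau=\cos(3\pi/10)$. In particular the maximum principle fails: a macroscopic part of the chain is hotter than the hot bath.
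\end{abstract}
\maketitle

\section{Introduction}
A basic problem of nonequilibrium statistical mechanics is to find the temperature profile and the heat flux of a crystal placed between two heat baths \cite{BLR}. For the Fermi-Pasta-Ulam-Tsingou (FPUT) $\beta$-chain, simulations show that Fourier's law fails, see the review \cite{LLP}. At weak anharmonicity the chain is modelled by the phonon Boltzmann equation \cite{GLM2}, whose collision frequency degenerates like $|k|^{5/3}$ at small wave numbers \cite{P}. Lukkarinen and Spohn \cite{LS} proved that the kinetic current correlation decays like $t^{-3/5}$, which suggests a conductivity of order $L^{2/5}$ for a chain of length $L$. Mellet and Merino-Aceituno \cite{MM} derived a fractional heat equation of order $8/5$ from the linearised equation on the whole line. For the nonlinear equation, the stability of equilibria with positive chemical potential was proved by Germain, La and Menegaki \cite{GLM} in the homogeneous case and by Menegaki and Xiang \cite{MX} on the line. The equation with thermostats was studied numerically in \cite{DV}.

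A nonlocal equation on the line does not determine the corresponding problem on an interval. For linear kinetic equations with one conservation law, inflow data lead to an exterior Dirichlet condition \cite{AS}, and other walls lead to other operators \cite{CMP}. Stationary profiles have been computed for L\'evy walks \cite{LP,DSD} and for a harmonic chain with conservative noise \cite{LMP}. They are monotone and behave at the boundary like a real power of the distance, called the meniscus exponent. To our knowledge the limiting problem, the profile and its boundary exponent have not been identified for the kinetic FPUT-$\beta$ equation, even after linearisation. This is the purpose of the present work.

Let $I=(0,1)$, $\T=(0,2\pi)$, $\om(k)=\sin(k/2)$ and $v=\om'$. The energy $W(x,k)$ of the mode $k\in\T$ at the position $Lx$, $x\in I$, solves
\begin{equation}\label{kin}
L^{-1}v\,\pa_xW=Q(W),\qquad W(0,k)=T_-\ \text{ for }v>0,\qquad W(1,k)=T_+\ \text{ for }v<0 .
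\end{equation}
The coupling constant is absorbed in $L$. Writing $\phi_i=\phi(k_i)$, the collision operator is the cubic expression
\[
Q(W)=\om\int WW_1W_2W_3\,\Sigma[\om/W]\,d\sigma_k,\qquad \Sigma[\phi]=\phi+\phi_1-\phi_2-\phi_3 .
\]
Here $k_3=k+k_1-k_2$ modulo $2\pi$, and $\sigma_k$ is the measure $\delta(\Sigma[\om])\,dk_1dk_2$ on the nontrivial resonances. Explicitly \cite{LS},
\begin{gather*}
k_1=\frac{k_2-k}2+2\arcsin\Big(\tan\frac{|k_2-k|}4\cos\frac{k+k_2}4\Big)\mod 2\pi,\qquad d\sigma_k=\frac{2\,dk_2}{\sqrt{F_+(k,k_2)}},\\
F_\pm(k,k')=\Big(\cos\frac k2+\cos\frac{k'}2\Big)^2\pm4\,\om(k)\om(k').
\end{gather*}
Solutions are understood to be bounded, and Lipschitz in $x$ for almost every $k$. Collisions conserve the energy and the number of phonons:
\begin{equation}\label{cons}
\int_\T Q(W)\,dk=0,\qquad\int_\T\om^{-1}Q(W)\,dk=0 .
\end{equation}
Thus the heat flux $J=\int vW\,dk$ does not depend on $x$. The local temperature is $\frac1{2\pi}\int W\,dk$. By \cite[Section 4]{LS}, the collision frequency $\nu=\om^2\int d\sigma_k$ is even under $k\mapsto2\pi-k$ and satisfies
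\begin{equation}\label{nu}
c\,\om^{5/3}\le\nu\le C\om^{5/3},\qquad\lim_{\om\to0}\om^{-5/3}\nu=w_0:=4\int_0^\infty\frac{dr}{\sqrt{2r+r^4}} .
\end{equation}

Our starting point is the moments method of Hittmeir and Merino-Aceituno \cite{HM}, who extended the approach of \cite{M,BMP} to several conservation laws. One projects the solution onto the collision invariants with the weight $\nu$. Each conservation law is then tested with an auxiliary function solving $\nu\chi-\e v\pa_x\chi=\nu\varphi$. In \cite{HM} the conserved quantities live on different time scales, so that only one of them diffuses. In our stationary problem the two quantities can be balanced by giving them different amplitudes, and both survive in the limit. We also use the auxiliary equation to obtain estimates which are uniform in $L$ and strong enough to control the nonlinearity. As in \cite{EGKM} for the classical Boltzmann equation, these combine $L^2$ and $L^\infty$ bounds. For a steady state with normal phonon conduction see \cite{BK}.

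The rest of this introduction describes the formal limit, fixes the function spaces and states the results. Section 2 contains the uniform estimates and the construction of the steady state. In Section 3 we pass to the limit in the weak formulation given by the auxiliary function. The theorems are proved in Section 4.

\subsection{Rescaled equation and formal limit}
Put
\[
\bar T=\frac{T_-+T_+}2,\qquad\delta=\frac{T_--T_+}{\bar T},\qquad\e=\frac1{L\bar T^2},\qquad\ell=\Big(\frac\e{2w_0}\Big)^{3/5},\qquad\la(k)=\frac{\e v}\nu .
\]
Then $W^\e=W/\bar T$ solves
\begin{equation}\label{resc}
\la\,\pa_xW^\e=\nu^{-1}Q(W^\e),\qquad W^\e(0,k)=1+\tfrac\delta2\ \text{ for }v>0,\qquad W^\e(1,k)=1-\tfrac\delta2\ \text{ for }v<0,
\end{equation}
and we write $J=\bar T\ell j^\e$. The mean free path $|\la|$ is comparable to $|v|(\ell/\om)^{5/3}$, so it is of order one for $k=2\ell s$ modulo $2\pi$ with $s\neq0$ fixed. For these long waves $\om/\ell\to|s|$ and $\la\to\la_0(s):=\operatorname{sgn}(s)|s|^{-5/3}$.

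Shorter waves should be close to a local equilibrium $1/W^\e=1/\theta-\ell b/(\theta^2\om)$, with temperature $\theta(x)$ and chemical potential $\ell b(x)/\theta(x)$. A long wave collides mostly with wave numbers of size $\ell^{1/3}\gg\ell$. Inserting the local equilibrium for its three partners gives, for the limit $w(x,s)$ of $W^\e(x,2\ell s)$,
\begin{equation}\label{lim1}
\la_0\,\pa_xw=\theta^2(\theta-w)+\frac{\theta b\,w}{|s|},\qquad w(0,s)=1+\tfrac\delta2\ \ (s>0),\qquad w(1,s)=1-\tfrac\delta2\ \ (s<0).
\end{equation}
The two unknown functions $\theta,b$ are determined by the two conservation laws:
\begin{equation}\label{lim2}
\int_0^\infty\big(w(x,s)-w(x,-s)\big)\,ds=j,\qquad\int_0^\infty\pa_x\big(w(x,s)-w(x,-s)\big)\frac{ds}s=0 .
\end{equation}

\subsection{The auxiliary operator and function spaces}
For $\la\ne0$ the equation $h+\la h'=f$ on $\R$ is solved by
\[
R_\la f(x)=\int_0^\infty e^{-z}f(x-\la z)\,dz,\qquad\|R_\la f\|_r\le\|f\|_r,\qquad\|R_\la f\|_\infty\le|\la|^{-1/r}\|f\|_r .
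\]
The adjoint of $R_\la$ is $R_{-\la}$, and $1-R_\la$ has the symbol $i\la\xi/(1+i\la\xi)$. Hence $2-R_\la-R_{-\la}=2(1-R_{-\la})(1-R_\la)$. Call $f\in L^2_{loc}(\R)$ \emph{admissible} if it is constant on $(-\infty,0)$ and on $(1,\infty)$. Then $(1-R_\la)f$ decays exponentially, and for admissible $f,\varphi$
\begin{equation}\label{parity}
\int f\,(2-R_\la-R_{-\la})\varphi\,dx=2\int(1-R_\la)f\,(1-R_\la)\varphi\,dx .
\end{equation}
If $\varphi$ is moreover smooth, then
\begin{equation}\label{smooth}
\|(1-R_\la)\varphi\|_2\le C_\varphi\min(|\la|,|\la|^{1/2}),\qquad\|(1-R_\la)\varphi\|_\infty\le C_\varphi\min(|\la|,1).
\end{equation}

Let $\cV$ be the space of pairs $(\varphi,\psi)$, where $\varphi\in H^{4/5}_{loc}(\R)$ is admissible and $\psi\in H^{1/5}(\R)$ vanishes outside $I$. Let $\cV_0$ be the subspace where $\varphi$ also vanishes outside $I$. The space $C_c^\infty(I)^2$ is dense in $\cV_0$. Hence the \emph{test pairs}, by which we mean those with $\varphi',\psi\in C_c^\infty(I)$, are dense in $\cV$. Put $\cH=L^2(\R^2,|s|^{5/3}dx\,ds)$ and $c_*=\cos(3\pi/10)$. With the unitary Fourier transform and $\hat\varphi:=\widehat{\varphi'}/(i\xi)$, define
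\begin{equation}\label{form}
\begin{split}
\cE(\varphi,\psi)&=\big\|(1-R_{\pm\la_0})(\varphi+\psi/|s|)\big\|_\cH^2\\
&=\frac{3\pi}{5c_*}\int_\R\Big(|\xi|^{8/5}|\hat\varphi|^2+2c_*|\xi|\operatorname{Re}\big(\hat\varphi\,\overline{\hat\psi}\,\big)+|\xi|^{2/5}|\hat\psi|^2\Big)d\xi .
\end{split}
\end{equation}
The second line follows from Plancherel's theorem and
\[
\int_\R\frac{|s|^{5/3-n}\,\xi^2}{|s|^{10/3}+\xi^2}\,ds=\frac{3\pi\,|\xi|^{(8-3n)/5}}{5\cos(3\pi(1-n)/10)},\qquad n=0,1,2 .
\]
We write $\cE(\cdot\,;\cdot)$ for the bilinear form and set $\|(\varphi,\psi)\|_\cV^2=\varphi(0)^2+\cE(\varphi,\psi)$. Since $c_*<1$, this Hilbert norm controls $\varphi$ in $C^{3/10}(\R)$ and $\psi$ in $L^{10/3}$, by the Sobolev embeddings.

Given $(\theta,b)\in\cV$ with $\theta(0)=1+\delta/2$ and $\theta(1)=1-\delta/2$, let $w$ solve the linear equation \eqref{lim1}. On $I$ we then have $w=R_{\la_0}(U+e)$, where
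\begin{equation}\label{def.e}
U=\theta+\frac b{|s|},\qquad e=\mathbf 1_I\Big((1-\theta^2)(w-U)+\frac{\theta b\,(w-\theta)}{|s|}\Big).
\end{equation}
We call $(\theta,b,j)$ a \emph{weak solution} of \eqref{lim1}--\eqref{lim2} if $e\in\cH$ and
\begin{equation}\label{weak}
\cE(\theta,b;\varphi,\psi)+\big\langle e,(1-R_{-\la_0})(\varphi+\psi/|s|)\big\rangle_\cH=j\,\big(\varphi(0)-\varphi(1)\big)\qquad\text{for all }(\varphi,\psi)\in\cV .
\end{equation}
This is \eqref{lim2} tested with $\varphi'$ and $\psi$, after moving $R_{\la_0}$ onto the test functions.

The term $e$ is quadratic in the deviation from equilibrium. Linear response is therefore described by the unique minimiser $(\theta_*,b_*)$ of
\begin{equation}\label{min}
\kappa_*=\min\{\cE(\varphi,\psi):\ (\varphi,\psi)\in\cV,\ \varphi(0)=1,\ \varphi(1)=0\}.
\end{equation}
With $|D|=(-\pa_x^2)^{1/2}$, it satisfies
\begin{equation}\label{EL}
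|D|^{8/5}\theta_*+c_*|D|\,b_*=0,\qquad c_*|D|\,\theta_*+|D|^{2/5}b_*=0\qquad\text{in }I .
\end{equation}
By uniqueness, $\theta_*(1-x)=1-\theta_*(x)$ and $b_*(1-x)=-b_*(x)$.

\subsection{Assumptions and main results}
\begin{ass}\label{ass}
We have $0<\e\le1$ and $|\delta|\le\delta_0$, where $\delta_0>0$ is a sufficiently small absolute constant. In particular $\delta_0$ does not depend on $L$.
\end{ass}

\begin{thm}\label{thm1}
There is an absolute constant $r_0>0$ such that, under Assumption \ref{ass}, problem \eqref{resc} has exactly one solution with $\|W^\e-1\|_\infty\le r_0$, and \eqref{lim1}--\eqref{lim2} has exactly one weak solution with $\|(\theta-1,b)\|_\cV+\|e\|_\cH\le r_0$. As $\e\to0$ with $\delta$ fixed,
\begin{equation}\label{conv}
\int_\T\sup_{x\in I}|W^\e(x,k)-\theta(x)|\,dk\to0,\qquad j^\e\to j .
\end{equation}
In particular the local temperature converges uniformly to $\bar T\theta$. Moreover
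\begin{equation}\label{resp}
\big\|\theta-(1-\tfrac\delta2+\delta\theta_*)\big\|_\infty+|j-\delta\kappa_*|\le C\delta^2 .
\end{equation}
\end{thm}

The next two theorems describe $\kappa_*$ and $\theta_*$. Both involve the number $\tau\approx0.178$ defined by
\[
\sinh(\pi\tau)=\cos(3\pi/10).
\]

\begin{thm}\label{thm2}
We have
\[
\kappa_*=\frac{2^{6/5}\,\Gamma(\frac{13}{10})^2\,|\Gamma(\frac7{10}+i\tau)|^2}{\pi\tau\,\Gamma(\frac7{10})^2}\approx3.04 .
\]
As $L\bar T^2\to\infty$ and $0\ne\delta\to0$, at arbitrary relative rates, the conductivity satisfies
\[
\frac{LJ}{T_--T_+}=\big(\kappa_*+o(1)\big)\,(2w_0)^{-3/5}\,\bar T^{-6/5}L^{2/5}.
\]
\end{thm}

\begin{thm}\label{thm3}
There are $A>0$ and $\phi_0\in\R$ such that
\[
\theta_*(x)=1+A\,x^{4/5}\cos(\tau\log x+\phi_0)+O(x^{3/2})\qquad\text{as }x\downarrow0 .
\]
Consequently there are $\delta_1>0$ and a nonempty open interval $I'\subset I$ with the following property. If $0<\delta\le\delta_1$ and $\e$ is small enough, depending on $\delta$, the local temperature is larger than $T_-$ on $I'$ and smaller than $T_+$ on $1-I'$.
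\end{thm}

\begin{rem}
On the whole line $b_*$ can be eliminated from \eqref{EL}. This leaves the operator $(1-c_*^2)|D|^{8/5}$, with a reduced coefficient as in \cite{MM}. On an interval the elimination is not allowed. The exterior Dirichlet problem for the scalar operator has a monotone solution and gives the constant $(1-c_*^2)\kappa_0\approx2.06$, with $\kappa_0$ from \eqref{k0}. Ignoring the phonon number gives $\kappa_0\approx3.15$. Neither is the correct value.
\end{rem}

\begin{rem}
Complex exponents are known for interface cracks in elasticity \cite{Wi}. Here the oscillation is very slow: the ratio of consecutive zeros tends to $e^{\pi/\tau}\approx5\cdot10^7$, so the overshoot should be hard to see in simulations. All our results concern the kinetic equation. We do not address its derivation from the Hamiltonian dynamics, nor large temperature differences.
\end{rem}

\section{A priori estimates and the boundary value problem}
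Constants are independent of $\e\in(0,1]$ and $\delta$ unless indicated otherwise. Note that $\ell<1/2$, since $w_0\approx8.9$.

\subsection{Properties of the collision operator}
For a bounded symmetric function $p$ of $(k,k_1,k_2,k_3)$, which may also depend on $x$, set
\[
\Lambda_pf=\frac\om\nu\int p\,\Sigma[\om f]\,d\sigma_k,\qquad\Lambda=\Lambda_1,\qquad\cM f=\frac\om\nu\sum_{i=1}^3\int\om_i|f_i|\,d\sigma_k .
\]
Then $-\Lambda$ is the linearisation of $Q/\nu$ at $W=1$, and $|f-\Lambda f|\le\cM f$. Let $|\cdot|_\nu$ be the norm of $L^2(\T,\nu\,dk)$. As in \cite{HM}, we use the orthogonal projection $\Pi$ in this weighted space onto the collision invariants $\operatorname{span}\{1,1/\om\}$, and write
\[
\Pi h=a_h+\frac\ell\om\,b_h,\qquad h^\perp=h-\Pi h,\qquad\text{so that}\quad|a_h|+\ell|b_h|\le C|h|_\nu .
\]
Besides \eqref{nu}, we use the following results of Lukkarinen and Spohn.
\begin{itemize}
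\item[(a)] The measure $dk\,d\sigma_k$ is invariant under $k\leftrightarrow k_1$, $k_2\leftrightarrow k_3$ and $(k,k_1)\leftrightarrow(k_2,k_3)$. Under $\sigma_k$, the variables $k_2,k_3$ have the density $K_2(k,\cdot)=2F_+^{-1/2}$, and $k_1$ has the density $K_1(k,\cdot)=4F_-^{-1/2}\mathbf 1_{F_->0}$. See \cite[Lemmas 3.4 and 3.5]{LS}.
\item[(b)] On $L^2(\nu\,dk)$ the operator $\Lambda$ is self-adjoint and nonnegative, $1-\Lambda$ is compact, and $\ker\Lambda=\operatorname{span}\{1,1/\om\}$. See \cite[Theorem 2.2 and Proposition 2.4]{LS}. Hence $\int h\,\Lambda h\,\nu\,dk\ge c|h^\perp|_\nu^2$.
\end{itemize}
By (a) we have $\Pi\Lambda_pf=0$, which includes \eqref{cons}. Also $\Lambda_pf=\Lambda_pf^\perp$.

Functions on $I$ are extended by zero unless stated otherwise. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R\times\T,\nu\,dx\,dk)$, and put
\begin{gather*}
\|f\|_*=\operatorname*{ess\,sup}_k\,\om^{4/3}\|f(\cdot,k)\|_2,\qquad\|f\|_Y=\ell^{-4/3}\big(\|f\|+\|f\|_*\big),\\
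\|h\|_X=\|h\|_\infty+\|h^\perp\|_Y,\qquad\|F\|_Z=\|\om F\|_\infty+\|F\|_Y .
\end{gather*}
Since $|\Pi f|\le C|f|_\nu/\om$, the projection $\Pi$ is bounded on $Y$. For fixed $\e$ the $X$-norm is equivalent to the norm of $L^\infty(I\times\T)$.

\begin{lem}\label{lem.K}
For $q>2$ and $i=1,2,3$ we have $\int|\phi_i|\,d\sigma_k\le C_q\,\om^{-1/2}\|\phi\|_{L^q(\T)}$. Moreover
\begin{equation}\label{M}
\|\cM f\|\le3\|f\|,\qquad\|\cM f(\cdot,k)\|_2\le C\om^{-7/6}\|f\|_*^{9/10}\|f\|^{1/10},\qquad\|\Lambda_pf\|_Z\le C\|p\|_\infty\|f\|_X .
\end{equation}
\end{lem}
\begin{proof}
For the first claim it suffices to show $\|K_i(k,\cdot)\|_r\le C_r\om^{-1/2}$ for $r<2$; similar bounds appear in \cite{LS,GLM}. For $K_2$ this follows from $F_+\ge4\om\om_2$. For $K_1$ let $t=k_1/2$, $\gamma=\cos(k/2)$ and $y(t)=(\gamma+\cos t)/\sqrt{\sin t}$. Then $F_-=(y^2-4\om)\sin t$. Since $1+\gamma\cos t\ge|\gamma+\cos t|$,
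\[
-y'=\frac{1+\gamma\cos t+\sin^2t}{2\sin^{3/2}t}>\frac{|y|}{2\sin t}.
\]
Thus $y$ decreases from $+\infty$ to $-\infty$, and $\{F_->0\}=(0,t_1)\cup(t_2,\pi)$. On $(0,t_1)$ integration gives $y^2\ge4\om\tan(t_1/2)/\tan(t/2)$, whence $F_-\ge8\om\sin((t_1-t)/2)$. The interval $(t_2,\pi)$ is treated by the symmetry $(\gamma,t)\mapsto(-\gamma,\pi-t)$. This proves the first claim.

The first bound in \eqref{M} follows from the Cauchy-Schwarz inequality and (a). For the second, put $m(k)=\om^{4/3}\|f(\cdot,k)\|_2$, so that $\|m\|_2\le C\|f\|$. The first claim with $q=5/2$ and H\"older's inequality give
\[
\|\cM f(\cdot,k)\|_2\le C\om^{-7/6}\|\om^{-1/3}m\|_{5/2}\le C\om^{-7/6}\|\om^{-1/3}\|_{20/7}\,\|m\|_\infty^{9/10}\|m\|_2^{1/10}.
\]
The third follows from $|\Lambda_pf|\le\|p\|_\infty(|f^\perp|+\cM f^\perp)$ and $\om|\Lambda_pf|\le4\|p\|_\infty\|f\|_\infty$.
\end{proof}

The next lemma controls the nonlinearity. Its point is that a bounded function can have a component along the unbounded invariant $1/\om$ only if its microscopic part compensates for it.

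\begin{lem}\label{lem.prod}
For $h,\tilde h\in L^\infty(I\times\T)$,
\[
\|(h-a_h)^2\|_Y\le C\|h\|_\infty\|h^\perp\|_Y,\qquad\|h\tilde h\|_X\le C\big(\|h\|_\infty\|\tilde h\|_X+\|\tilde h\|_\infty\|h\|_X\big).
\]
\end{lem}
\begin{proof}
We may assume $h,\tilde h\ne0$. Let $g=h^\perp$ and $u=h-a_h=g+\ell b_h/\om$. Choose $\eta=C\|h\|_\infty$ such that $|u|,\ell|b_h|\le\eta$. Fix $x$ and put $r=\ell|b_h(x)|/\eta\le1$. Then
\[
u^2\le2\eta|g|+2\eta^2m,\qquad m=\min(1,r/\om)^2,\qquad|m|_\nu+\sup_k\om^{4/3}m\le Cr^{4/3}.
\]
On $\{\om\le r/2\}$ we have $|g|\ge\eta r/\om-\eta\ge\eta$. Hence $\eta r^{4/3}\le C|g(x,\cdot)|_\nu$. Taking $L^2$ norms in $x$ gives the first inequality.

For the second we use, with the analogous notation for $\tilde h$, the identity $(h\tilde h)^\perp=(a_h\tilde g+a_{\tilde h}g+u\tilde u)^\perp$. It remains to note that $2|u\tilde u|\le\beta u^2+\tilde u^2/\beta$ for $\beta=\|\tilde h\|_\infty/\|h\|_\infty$.
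\end{proof}

\subsection{A priori estimates and well-posedness}
Write $R=R_{\la(k)}$. For $a,b\in L^2(I)$ let
\[
[a,b]_\e^2=\int_\R\big(n^{8/5}|\hat a|^2+n^{2/5}|\hat b|^2\big)d\xi,\qquad n(\xi)=\min(|\xi|,1/\e),
\]
and let $a^\flat,b^\flat$ be the parts of $a,b$ with frequencies $|\xi|\le1/\e$. The support condition gives $\int_{-1}^1|\hat a|^2\le\|a\|_2^2/\pi$, and likewise for $b$. Therefore
\begin{equation}\label{flat}
\|a^\flat\|_{H^{4/5}}+\|b^\flat\|_{H^{1/5}}+\e^{-4/5}\|a-a^\flat\|_2+\e^{-1/5}\|b-b^\flat\|_2\le C[a,b]_\e .
\end{equation}

\begin{lem}\label{lem.macro}
Let $U=a+\ell b/\om$ with $a,b\in L^2(I)$. Let $e$ vanish for $x\notin I$, with $\|e\|<\infty$, and put $f=R(U+e)$ on $\R\times\T$. Then
\begin{equation}\label{macro}
c\,\ell^{4/3}[a,b]_\e\le\|(1-R)U\|\le\|f-U\|+\|e\|,\qquad\|(1-R)U\|_*\le C\ell^{4/3}[a,b]_\e .
\end{equation}
If $[a,b]_\e+\|e\|_Y\le N$, then
\begin{equation}\label{point}
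|f-a^\flat|\le CN\Big(\frac\ell{\om|v|}\Big)^{1/2},\qquad|f|\le CN|v|^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
We have $(1-R)U=Re-(f-U)$ and
\[
\|(1-R)U\|^2=\int_\R\int_\T\frac{\la^2\xi^2}{1+\la^2\xi^2}\Big|\hat a+\frac\ell\om\hat b\Big|^2\nu\,dk\,d\xi .
\]
Let $\rho=(\e n)^{3/5}\le1$. On $\{\rho/4\le\om\le\rho/2\}$ we have $|\la\xi|\ge c$. As $1$ and $1/y$ are linearly independent on $[1/4,1/2]$, the inner integral is at least $c\rho^{8/3}(|\hat a|^2+\ell^2\rho^{-2}|\hat b|^2)$. This proves the first chain in \eqref{macro}. Now put $t=\ell/\om$. The symbol of $1-R$ is bounded by $C\min(1,t^{5/3}n)$, hence by both $Ct^{4/3}n^{4/5}$ and $Ct^{1/3}n^{1/5}$. This gives the last bound in \eqref{macro}.

For \eqref{point} write
\[
f-a^\flat=(R-1)a^\flat+tRb^\flat+R\big(a-a^\flat+t(b-b^\flat)+e\big).
\]
By \eqref{flat}, $a^\flat$ is bounded by $CN$ in $C^{3/10}$, and $b^\flat$ in $L^{10/3}$. Since $t\ge\ell$, the last bracket is bounded by $CNt^{4/3}$ in $L^2_x$. Hence
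\[
|f-a^\flat|\le CN\big(|\la|^{3/10}+t|\la|^{-3/10}+t^{4/3}|\la|^{-1/2}\big)\le CN(t/|v|)^{1/2}.
\]
This also gives the second bound when $t\le1$. For $t>1$ we have $|v|\ge c$, and so $|f|\le|\la|^{-1}\|U+e\|_{L^1(I)}\le CNt^{-5/3}t^{4/3}\le CN$.
\end{proof}

Fix $\zeta_0$ with $\zeta_0'\in C_c^\infty(I)$, $\zeta_0(0)=1/2$ and $\zeta_0(1)=-1/2$, and let $\zeta=\delta\zeta_0$ on $\R$.

\begin{prop}\label{prop.lin}
Let $\delta\in\R$, $\Pi F=0$ and $N=|\delta|+\|F\|_Z<\infty$. Then the problem
\[
\la\pa_xh+\Lambda h=F,\qquad h(0,k)=\delta/2\ \ (v>0),\qquad h(1,k)=-\delta/2\ \ (v<0)
\]
has a unique bounded solution. With $\tilde a=\mathbf 1_I(a_h-\zeta)$, it satisfies
\begin{equation}\label{lin}
\|h\|_X+[\tilde a,b_h]_\e\le CN,\qquad|h-\zeta-\tilde a^\flat|\le CN\Big(\frac\ell{\om|v|}\Big)^{1/2}\quad\text{on }I\times\T .
\end{equation}
\end{prop}
\begin{proof}
Let $z=(R-1)\zeta$. By \eqref{smooth}, $\|z\|_Y\le C|\delta|$ and $|z|\le C|\delta|\min(1,\ell/\om)$. The function $f=h-R\zeta$ has to solve
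\[
\la\pa_xf+\Lambda f=\tilde F:=F+\mathbf 1_I(z-\Lambda z)
\]
with zero inflow, and $\|\tilde F\|_Z\le CN$. Let $U$ be as in Lemma \ref{lem.macro}. Since $\la$ is odd under $k\mapsto2\pi-k$ while $U$ and $\nu$ are even, \eqref{parity} gives
\begin{equation}\label{src}
\langle\tilde F,U\rangle=\langle z,U\rangle=\langle z,(1-R)U\rangle .
\end{equation}

\emph{Step 1: the $L^2$ estimate.} Let $0\le\eta\le1$, and let $f\in L^2(I\times\T,\nu)$ solve $\la\pa_xf+\Lambda f+\eta f=\tilde F$ with zero inflow. On $I$ put $U=\Pi f$, $g=f^\perp$ and $e=g-\Lambda g-\eta f+\tilde F$. Then $f=R(U+e)$ on $I$, and we extend $f$ to $\R$ by this formula. The extension vanishes on the inflow side and decays exponentially from the outgoing value $f_{out}$ on the other side. Thus
\[
\int_I\la f\pa_xf\,dx=\tfrac12|\la|f_{out}^2=\int_{\R\setminus I}f^2dx .
\]
Let $E^2=\|f-U\|^2+\eta\|\mathbf 1_If\|^2$. Testing the equation with $f$ and using (b), \eqref{src} and \eqref{macro}, we obtain
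\[
cE^2\le\langle\tilde F,g\rangle+\langle z,(1-R)U\rangle,\qquad\|(1-R)U\|\le C(E+N\ell^{4/3}).
\]
Therefore $E^2\le CN\ell^{4/3}(E+N\ell^{4/3})$, which gives
\begin{equation}\label{L2}
\|f-U\|\le CN\ell^{4/3},\qquad[a_f,b_f]_\e\le CN .
\end{equation}
For $\eta>0$ a solution exists, because $\la\pa_x$ with zero inflow is maximal accretive and $\Lambda$ is bounded and nonnegative. By \eqref{L2} and \eqref{flat} we can take a weak limit as $\eta\to0$. The estimate for $\eta=0$ gives uniqueness. From now on $\eta=0$.

\emph{Step 2: $f$ is bounded.} In this step constants may depend on $\e$. On nonnegative functions, $\mathcal A=\nu\cM$ has a symmetric kernel whose rows are bounded in $L^{3/2}$, by Lemma \ref{lem.K}. By Young's inequality it maps $L^p(\T)$ to $L^q(\T)$ for $1\le p\le3$ and $1/q=1/p-1/3$.

We have $\e v\pa_xf+\nu f=S$ with $S\in L^2(I\times\T)$ and $|S|\le\mathcal A|f|+C$. Let $m_r(k)=\|f(\cdot,k)\|_{L^r(I)}$. Since $\nu+\e|v|\ge c$, Duhamel's formula gives $m_2\in L^2(\T)$ and
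\[
m_\infty\le C|v|^{-1/2}(\mathcal Am_2+1),\qquad m_\infty\le C(\mathcal Am_\infty+1).
\]
As $\mathcal Am_2\in L^6$, the first inequality shows $m_\infty\in L^1$. The second then gives successively $m_\infty\in L^{3/2},L^3,L^\infty$. In particular $\|g\|_*<\infty$.

\emph{Step 3: uniform bounds.} On $I$ we have $g=(R-1)U+Re$ and $|e|\le\cM g+|\tilde F|$. By \eqref{M}, \eqref{macro} and \eqref{L2},
\[
\|g\|_*\le CN\ell^{4/3}+C\|g\|_*^{9/10}(N\ell^{4/3})^{1/10}.
\]
Hence $\|g\|_Y+\|e\|_Y\le CN$, and \eqref{point} gives $m_\infty\le CN|v|^{-1/2}$. This bounds $f$ for $\om\le1/2$ and shows $\|m_\infty\|_1\le CN$. For $\om\ge1/2$ we use $f=R\,\mathbf 1_I(f-\Lambda f+\tilde F)$ and Lemma \ref{lem.K}:
\[
m_\infty(k)\le C\|m_\infty\|_3+CN\le C\|m_\infty\|_\infty^{2/3}N^{1/3}+CN .
\]
Thus $\|m_\infty\|_\infty\le CN$. Since $h=\zeta+z+f$ on $I$, we get $\|h\|_X\le CN$. The other bounds in \eqref{lin} follow from Lemma \ref{lem.macro}, with $U$ replaced by $U+\mathbf 1_I\Pi z=\tilde a+\ell b_h/\om$ and $e$ by $e-\mathbf 1_I\Pi z$.
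\end{proof}

\begin{cor}\label{cor}
Let $r_0$ and then $\delta_0$ be small enough. Under Assumption \ref{ass}, problem \eqref{resc} has exactly one solution $W^\e=1+h$ with $\|h\|_\infty\le r_0$. It satisfies \eqref{lin} with $N=|\delta|$, and $\|Q(W^\e)/\nu\|_Y\le C|\delta|$. Moreover there are numbers $\kappa^\e$, independent of $\delta$, such that
\begin{equation}\label{unif}
|j^\e-\delta\kappa^\e|\le C\delta^2 .
\end{equation}
\end{cor}
\begin{proof}
Let $p_1,p_2$ be the first two elementary symmetric polynomials in $h,h_1,h_2,h_3$. Expanding $Q$ and using $\Sigma[\om]=0$ gives
\[
\nu^{-1}Q(1+h)=-\Lambda h+\cN(h),\qquad\cN(h)=-\Lambda_{p_1+p_2}h+\Lambda_{1+p_1}(h^2)-\Lambda(h^3).
\]
Thus $\Pi\cN(h)=0$. For $\|h\|_\infty,\|\tilde h\|_\infty\le1$, Lemmas \ref{lem.K} and \ref{lem.prod} yield
\[
\|\cN(h)\|_Z\le C\|h\|_\infty\|h\|_X,\qquad\|\cN(h)-\cN(\tilde h)\|_Z\le C(\|h\|_X+\|\tilde h\|_X)\|h-\tilde h\|_X .
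\]
Let $C_0$ be the constant in \eqref{lin}. For small $\delta$, solving the linear problem with $F=\cN(h)$ is a contraction on $\{\|h\|_X\le2C_0|\delta|\}$. Any solution with $\|h\|_\infty\le r_0$ satisfies $\|h\|_X\le C_0|\delta|+Cr_0\|h\|_X$, so it lies in this ball.

The fixed point differs by $O(\delta^2)$ in $X$ from the solution with $F=0$, which is linear in $\delta$. Hence \eqref{unif} follows from the bound
\[
\Big|\int_I\int_\T vf\,dk\,dx\Big|\le C\ell\|f\|_\infty+\|f^\perp\|\Big(\int_{\om>\ell}\frac{dk}\nu\Big)^{1/2}\le C\ell\|f\|_X,
\]
in which we used that $v\,\Pi f$ is odd.
\end{proof}

\section{Weak formulation and auxiliary equation}
\subsection{The weak formulation}
Write $U^\e=\Pi W^\e=a^\e+\ell b^\e/\om$ on $I$. Outside $I$ put $a^\e=1+\zeta$ and $b^\e=0$. Then \eqref{resc}, including its boundary conditions, reads
\[
W^\e=R(U^\e+e^\e)\ \text{ on }I,\qquad e^\e=\mathbf 1_I\big(W^\e-U^\e+\nu^{-1}Q(W^\e)\big).
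\]
By Corollary \ref{cor}, \eqref{macro} and \eqref{smooth},
\begin{equation}\label{bounds}
\|e^\e\|_Y+\ell^{-4/3}\|(1-R)U^\e\|_*\le C|\delta| .
\end{equation}

Given a test pair $(\varphi,\psi)$, put $\Phi^\e=\varphi+\ell\psi/\om$. Following \cite{HM}, we introduce the auxiliary function $\chi^\e=R_{-\la}\Phi^\e$, which solves
\[
\nu\chi^\e-\e v\,\pa_x\chi^\e=\nu\Phi^\e .
\]
Since $\pa_x\Phi^\e$ is supported in $I$, for almost every $k$
\[
\int_IW^\e\la\pa_x\Phi^\e dx=\int_\R(U^\e+e^\e)\la\pa_x\chi^\e dx=\int_\R(U^\e+e^\e)(\chi^\e-\Phi^\e)\,dx .
\]
We add the identities for $k$ and $2\pi-k$ and integrate against $\nu\,dk$ over $(0,\pi)$. By \eqref{cons} the left-hand side becomes $\e\ell j^\e(\varphi(1)-\varphi(0))$. On the right we apply \eqref{parity} to the term containing $U^\e$. This gives the exact weak formulation
\begin{equation}\label{weak.e}
\frac1{\e\ell}\big\langle(1-R)U^\e,(1-R)\Phi^\e\big\rangle+\frac1{\e\ell}\big\langle e^\e,\Phi^\e-\chi^\e\big\rangle=j^\e\big(\varphi(0)-\varphi(1)\big).
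\end{equation}

\subsection{Convergence properties}
By \eqref{lin}, \eqref{flat} and the compact Sobolev embeddings, every sequence $\e\to0$ has a subsequence along which $\tilde a^\flat$ converges uniformly on $I$ and
\[
a^\e\to\theta,\quad b^\e\to b\quad\text{in }L^2(I),\qquad(\theta-1-\zeta,b)\in\cV_0,\qquad\|(\theta-1,b)\|_\cV\le C|\delta| .
\]
The pointwise bound in \eqref{lin} gives the first limit in \eqref{conv} along this subsequence, which we now fix. Define $w,U,e$ from $(\theta,b)$ by \eqref{lim1} and \eqref{def.e}.

\begin{lem}\label{lem.close}
For almost every $s$, with $k=2\ell s$ modulo $2\pi$, we have $W^\e(\cdot,k)\to w(\cdot,s)$ uniformly on $I$ and $e^\e(\cdot,k)\rightharpoonup e(\cdot,s)$ in $L^2(I)$.
\end{lem}
\begin{proof}
Constants may depend on $s$. For small $\delta_0$, both $W^\e$ and $a^\e$ take values in $[1/2,2]$. Put $u=W^\e-a^\e$ and
\[
G=\frac1{W^\e}-\frac1{a^\e}+\frac{\ell b^\e}{(a^\e)^2\om}=\frac1{(a^\e)^2}\Big(\frac{u^2}{W^\e}-(W^\e)^\perp\Big).
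\]
Lemma \ref{lem.prod} gives $\|G\|_Y\le C$. Since $\Sigma[\om/W^\e]=\Sigma[\om G]$,
\[
\big|\nu^{-1}Q(W^\e)-(a^\e)^3W^\e G\big|\le C\cM G+C|G|\sum_{i=1}^3\frac{\om^2}\nu\int|u_i|\,d\sigma_k .
\]
At $k=2\ell s$ we have $\|G(\cdot,k)\|_2\le C$, and $\|\cM G(\cdot,k)\|_2\le C\ell^{4/3-7/6}=C\ell^{1/6}$ by \eqref{M}. Furthermore $\|u(\cdot,k')\|_2\le C\min(1,\ell/\om(k'))$, and this function of $k'$ has $L^3$ norm $O(\ell^{1/3})$. By Lemma \ref{lem.K} the last sum is therefore bounded in $L^2(I)$ by $C\om^{-1/6}\ell^{1/3}\le C\ell^{1/6}$. We conclude that
\[
\la\pa_xW^\e=(a^\e)^2(a^\e-W^\e)+\frac\ell\om\,a^\e b^\e W^\e+O(\ell^{1/6})\qquad\text{in }L^1(I).
\]
The coefficients of this linear equation converge in $L^1(I)$ to those of \eqref{lim1}. Gronwall's lemma gives the uniform convergence of $W^\e$. It follows that $e^\e=W^\e+\la\pa_xW^\e-U^\e$ converges to $e$ in $L^1(I)$. It is bounded in $L^2(I)$ by \eqref{bounds}.
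\end{proof}

\begin{lem}\label{lem.limit}
Along the subsequence, $j^\e$ converges to some $j$. The triple $(\theta,b,j)$ is a weak solution of \eqref{lim1}--\eqref{lim2}, and $\|e\|_\cH\le C|\delta|$.
\end{lem}
\begin{proof}
Substitute $k=2\ell s$ modulo $2\pi$, with $|s|<\pi/(2\ell)$. Then $\om/\ell$ is comparable to $|s|$, and
\[
\frac{\nu\,dk}{\e\ell}=\frac{2\nu}\e\,ds,\qquad\frac{2\nu}\e\to|s|^{5/3},\qquad\frac{2\nu}\e\le C|s|^{5/3}.
\]
Lemma \ref{lem.close}, \eqref{bounds} and Fatou's lemma give $\|e\|_\cH\le C|\delta|$.

For fixed $s$, the functions $(1-R_\la)U^\e$ and $(1-R_{\pm\la})\Phi^\e$ converge strongly in $L^2(\R)$ to $(1-R_{\la_0})U$ and $(1-R_{\pm\la_0})(\varphi+\psi/|s|)$. So the $x$-integrals in \eqref{weak.e} converge for almost every $s$. By \eqref{bounds} and \eqref{smooth},
\[
\|(1-R)U^\e\|_{L^2_x}+\|e^\e\|_{L^2_x}\le C|s|^{-4/3},\qquad\|(1-R_{\pm\la})\Phi^\e\|_{L^2_x}\le C\min(|s|^{-1},|s|^{-5/3}).
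\]
The $s$-integrands are thus dominated by the integrable function $C\min(|s|^{-2/3},|s|^{-4/3})$. Hence the left-hand side of \eqref{weak.e} converges to that of \eqref{weak}. Choosing $\varphi=\zeta_0$ shows that $j^\e$ converges. This proves \eqref{weak} for test pairs, and by \eqref{form} and density for all of $\cV$.
\end{proof}

\section{Derivation of the macroscopic profile and of the conductivity}
\subsection{Derivation of the nonlinear fractional system}
\begin{proof}[Proof of Theorem \ref{thm1}]
We begin with a linear estimate. Let $(\varphi,\psi)\in\cV$, and let $f\in\cH$ vanish for $x\notin I$. Put $\Phi=\varphi+\psi/|s|$, $y=R_{\la_0}(\Phi+f)$ and $N=\|(\varphi,\psi)\|_\cV+\|f\|_\cH$. Then
\begin{equation}\label{linlim}
\|y-\Phi\|_\cH\le N,\qquad\int_\R|s|^{-1/3}\sup_x|y-\varphi|^2\,ds\le CN^2 .
\end{equation}
The first bound follows from \eqref{form}. For the second, we use $\varphi\in C^{3/10}$, $\psi\in L^1\cap L^{10/3}$ and $f(\cdot,s)\in L^1\cap L^2$ to get
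\begin{gather*}
|(R_{\la_0}-1)\varphi|+|s|^{-1}|R_{\la_0}\psi|\le CN\min(1,|s|^{-1/2}),\\
|R_{\la_0}f|\le\min(|s|^{5/3},|s|^{5/6})\|f(\cdot,s)\|_2\le|s|\,\|f(\cdot,s)\|_2 .
\end{gather*}

Now take a weak solution with $\|(\theta-1,b)\|_\cV+\|e\|_\cH\le r\le1$. Apply \eqref{linlim} to $(\theta-1,b,e)$ and insert the result in \eqref{def.e}, using
\[
\big\|b\,(w-\theta)/|s|\big\|_\cH^2\le\|b\|_2^2\int_\R|s|^{-1/3}\sup_{x\in I}|w-\theta|^2ds .
\]
This gives $\|e\|_\cH\le Cr^2$. For two such solutions, with differences denoted by dots, the same argument gives
\[
\|\dot e\|_\cH\le Cr\big(\|(\dot\theta,\dot b)\|_\cV+\|\dot e\|_\cH\big).
\]
Testing the difference of the equations \eqref{weak} with $(\dot\theta,\dot b)\in\cV_0$ yields $\|(\dot\theta,\dot b)\|_\cV\le\|\dot e\|_\cH$. For small $r=r_0$ the two solutions therefore coincide, and \eqref{weak} determines $j$.

If $\delta_0$ is small, all the limits in Lemma \ref{lem.limit} lie in this uniqueness class. Together with Corollary \ref{cor}, this proves the existence and uniqueness statements, and \eqref{conv} for the whole family.

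Finally, $(\theta_*,b_*)$ is $\cE$-orthogonal to $\cV_0$, and $\|e\|_\cH\le C\delta^2$. Testing \eqref{weak} with the pair $(\theta-1+\delta/2-\delta\theta_*,\,b-\delta b_*)\in\cV_0$ shows that this pair is $O(\delta^2)$ in $\cV$. Testing with $(\theta_*,b_*)$ gives $j=\delta\kappa_*+O(\delta^2)$. This is \eqref{resp}.
\end{proof}

\subsection{Computation of the conductivity}
We expand in Bessel functions, as in Tranter's method for dual integral equations \cite{Sn}. This turns \eqref{min} into a problem for a Cauchy matrix. We solve it by comparing two bilinear forms. One comes from a commutator of rank two, as for the integrable operators of \cite{IIKS}. The other comes from dilations, in the spirit of the Pohozaev identity \cite{RS}. We use the classical formulas \cite{Wa}
\begin{equation}\label{bessel}
\int_0^\infty J_\mu J_{\mu'}\frac{dt}t=\frac2\pi\,\frac{\sin(\pi(\mu-\mu')/2)}{\mu^2-\mu'^2},\qquad t\frac d{dt}(J_\mu+J_{\mu+2})=\mu J_\mu-(\mu+2)J_{\mu+2},
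\end{equation}
where $\mu,\mu'>0$ and the integral equals $1/(2\mu)$ for $\mu=\mu'$. Let $V_\mu$ be the closed real span of $J_\mu,J_{\mu+2},\dots$ in $L^2((0,\infty),dt/t)$, and put
\[
d(p,q)=\min\Big\{\int_0^\infty(A^2+2c_*AB+B^2)\frac{dt}t:\ A\in\sqrt{2p}\,J_p+V_{p+2},\ B\in V_q\Big\}.
\]

\begin{lem}\label{lem.d}
For $p\in\mathcal P=\frac3{10}+2\mathbb N_0$ and $q\in\mathcal Q=\frac{17}{10}+2\mathbb N_0$,
\begin{equation}\label{prod}
d(p,q)=\prod_{m=0}^\infty\frac{1+4\tau^2/(q+p+2m)^2}{1+4\tau^2/(q-p+2m)^2}.
\end{equation}
\end{lem}
\begin{proof}
Let $u_\mu=\sqrt{2\mu}$. For the $n$-th element $\mu$ of $\mathcal P$ or $\mathcal Q$, $n\ge0$, we take the basis function $(-1)^nu_\mu J_\mu$. Each of the two families is orthonormal. Expand $A$ in the first and $B$ in the second. The quadratic form becomes $(Mf,f)$ on $l^2(\mathcal P\cup\mathcal Q)$, with $1-c_*\le M\le1+c_*$. The two diagonal blocks of $M$ are identities, and
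\[
M_{\mu\mu'}=M_{\mu'\mu}=\gamma\,\frac{u_\mu u_{\mu'}}{\mu^2-\mu'^2}\quad(\mu\in\mathcal P,\ \mu'\in\mathcal Q),\qquad\gamma=-\frac{2c_*}\pi\sin\frac{7\pi}{10}.
\]

\emph{Step 1: a quotient of dimension at most two.} Let $H=\operatorname{diag}(\mu^2)$. Call $f$ \emph{balanced} if $\sum_{\mathcal P}u_\mu f_\mu=\sum_{\mathcal Q}u_\mu f_\mu=0$. These sums converge absolutely if $Hf\in l^2$. The entries of $HM-MH$ are $\pm\gamma u_\mu u_{\mu'}$ in the off-diagonal blocks and zero otherwise. Hence
\begin{equation}\label{comm}
HMf=MHf\qquad\text{if $Hf\in l^2$ and $f$ is balanced.}
\end{equation}
Let $\cD$ be the space of $f\in l^2$ for which $Mf$ has finite support. Let $\cD_0$ consist of the balanced $f\in\cD$ with $Hf\in l^2$. For finitely supported $y$, the sequence $f=H^{-1}M^{-1}Hy$ is balanced if $y$ satisfies two linear conditions. In that case \eqref{comm} gives $Mf=y$, so that $M^{-1}y\in\cD_0$. Therefore $\dim\cD/\cD_0\le2$.

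\emph{Step 2: two forms on the quotient.} Let $\pi_\mu$ be the sum of $u_{\mu'}f_{\mu'}$ over the $\mu'\le\mu$ in the family of $\mu$, an empty sum being zero. Define
\[
(Gf)_\mu=\tfrac12u_\mu(\pi_\mu+\pi_{\mu-2}).
\]
Within each family $G$ is lower triangular, with diagonal entries $\mu$. For $f,h\in\cD$ consider the finite sums
\[
S(f,h)=(Gf,Mh)+(Mf,Gh),\qquad\Omega(f,h)=(Hf,Mh)-(Mf,Hh).
\]
We claim that both vanish if $f\in\cD_0$. For $\Omega$ this is \eqref{comm}.

To treat $S$, note that by \eqref{bessel} $G$ represents $t\,d/dt$ on finitely supported balanced sequences. For two such sequences, integration by parts gives
\begin{equation}\label{dil}
(MGf,h)+(Mf,Gh)=0 .
\end{equation}
If $f\in\cD_0$, then $\pi_\mu\to0$, and Hardy's inequality gives
\[
\sum\mu\,\pi_\mu^2\le C\sum\mu^3(\pi_\mu-\pi_{\mu-2})^2\le C\|Hf\|^2_{l^2}.
\]
Truncating the sequence $(\pi_\mu)$ thus produces finitely supported balanced $f^n$ with $f^n\to f$ and $Gf^n\to Gf$ in $l^2$. So \eqref{dil} extends to $f\in\cD_0$. It says that $MGf+G^TMf\in l^2$ is orthogonal to all finitely supported balanced $h$. These are dense, because $(u_\mu)$ is not square summable in either family. Hence $MGf+G^TMf=0$, which proves the claim.

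Thus the symmetric form $S$ and the antisymmetric form $\Omega$ are defined on a space of dimension at most two. Both $\Omega(f,h)^2$ and the Gram determinant of $S$ are constant multiples of $\det(f,h)^2$ there. Consequently there is $(\alpha_0,\alpha)\ne(0,0)$ such that
\begin{equation}\label{rel}
\alpha_0\,\Omega(f,h)^2=\alpha\big(S(f,f)S(h,h)-S(f,h)^2\big)\qquad\text{for all }f,h\in\cD .
\end{equation}

\emph{Step 3: a recursion.} Let $M'$ be the compression of $M$ to the indices $\ge p$ in $\mathcal P$ and $\ge q$ in $\mathcal Q$. Let $f,h$ be the columns $p,q$ of $(M')^{-1}$, extended by zero. They belong to $\cD$, and $f_q=h_p$. By triangularity,
\[
S(f,f)=2pf_p,\qquad S(h,h)=2qh_q,\qquad S(f,h)=(p+q)f_q,\qquad\Omega(f,h)=(q^2-p^2)f_q .
\]
The number $\rho=f_q^2/(f_ph_q)\ge0$ is bounded away from $1$, uniformly in $p,q$, by the bounds on $M$. The Schur complement formula gives $d(p,q)=1/f_p$ and $d(p,q+2)=1/(f_p(1-\rho))$. Relation \eqref{rel} becomes
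\[
\rho\,(p+q)^2\big(\alpha_0(p-q)^2+\alpha\big)=4\alpha pq .
\]
If $\alpha_0=0$, then $\rho\to1$ as $p,q\to\infty$ with $p-q$ fixed, which is impossible. So we may take $\alpha_0=1$. Choosing $|p-q|$ large shows that $\alpha=4\tilde\tau^2$ for some $\tilde\tau\ge0$. Solving for $\rho$, we find
\begin{equation}\label{rec}
\frac{d(p,q)}{d(p,q+2)}=1-\rho=\frac{1+4\tilde\tau^2/(q+p)^2}{1+4\tilde\tau^2/(q-p)^2}.
\end{equation}

\emph{Step 4: two limits.} Let
\[
\beta=\sum_{\mu\in\mathcal Q,\ \mu\ge q}M_{p\mu}^2=\gamma^2\sum_{\mu\in\mathcal Q,\ \mu\ge q}\Big(\frac1{(\mu-p)^2}-\frac1{(\mu+p)^2}\Big).
\]
Then
\[
\max\Big(1-c_*^2,\ 1-\frac\beta{1-c_*}\Big)\le d(p,q)\le1-\beta .
\]
The lower bounds follow from $A^2+2c_*AB+B^2\ge(1-c_*^2)A^2$ and from $M\ge1-c_*$. For the upper bound take $A=\sqrt{2p}J_p$ and minimise in $B$.

As $q\to\infty$ we have $\beta\to0$ and $d(p,q)\to1$. So \eqref{rec} yields \eqref{prod} with $\tilde\tau$ in place of $\tau$. As $p\to\infty$ we have $\beta\to\frac{\gamma^2}4\sum_{m\in\mathbb Z}(m+\frac7{10})^{-2}=c_*^2$, and so $d(p,q)\to1-c_*^2$. Passing to this limit in the product gives
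\[
\frac1{1-c_*^2}=\prod_{m\in\mathbb Z}\Big(1+\frac{\tilde\tau^2}{(m+\frac7{10})^2}\Big)=1+\frac{\sinh^2\pi\tilde\tau}{\sin^2(7\pi/10)} .
\]
Since $\sin^2(7\pi/10)=1-c_*^2$, this means $\sinh\pi\tilde\tau=c_*$, that is $\tilde\tau=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In \eqref{min} we may restrict to pairs for which $\varphi'$ is even and $\psi$ is odd in $y=2x-1$. For $\xi=2t>0$ the functions
\[
A(t)=\xi^{3/10}e^{i\xi/2}\,\widehat{\varphi'}(\xi),\qquad B(t)=i\,\xi^{7/10}e^{i\xi/2}\,\hat\psi(\xi)
\]
are then real, and \eqref{form} becomes
\[
\cE(\varphi,\psi)=\frac{6\pi}{5c_*}\int_0^\infty(A^2+2c_*AB+B^2)\frac{dt}t .
\]
By Gegenbauer's formula \cite{Wa}, $\int_{-1}^1(1-y^2)^{\mu-1/2}C_n^\mu(y)e^{-ity}dy$ is a nonzero real multiple of $i^nt^{-\mu}J_{n+\mu}(t)$. Therefore
\[
\varphi'=(1-y^2)_+^{-1/5}C_{2n}^{3/10}(y),\qquad\psi=(1-y^2)_+^{1/5}C_{2n+1}^{7/10}(y)
\]
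correspond to multiples of $A=J_{2n+3/10}$ and $B=J_{2n+17/10}$.

These functions are complete in the symmetric class. Indeed, for a symmetric test pair, the smooth functions $(1-y^2)^{1/5}\varphi'$ and $(1-y^2)^{-1/5}\psi$ can be approximated in $C^1[-1,1]$ by polynomials of the same parity. This approximates $\varphi'$ in $L^2$ and $\psi$ in $H^{1/5}$.

Only the term $n=0$ contributes to $\int\varphi'$. Letting $\xi\to0$, we see that the constraint $\int\varphi'=-1$ fixes the coefficient of $J_{3/10}$ in $A$ to be $-(2\pi)^{-1/2}4^{3/10}\Gamma(13/10)$. Hence
\begin{equation}\label{k0}
\kappa_*=\kappa_0\,d\big(\tfrac3{10},\tfrac{17}{10}\big),\qquad\kappa_0=\frac{2^{6/5}\Gamma(13/10)^2}{c_*}.
\end{equation}
By Lemma \ref{lem.d} and the product formulas for $\sinh$ and $\Gamma$,
\[
d\big(\tfrac3{10},\tfrac{17}{10}\big)=\prod_{m=0}^\infty\frac{1+\tau^2/(m+1)^2}{1+\tau^2/(m+\frac7{10})^2}=\frac{\sinh\pi\tau}{\pi\tau}\,\frac{|\Gamma(\frac7{10}+i\tau)|^2}{\Gamma(\frac7{10})^2}.
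\]
This is the stated value of $\kappa_*$.

By \eqref{unif}, \eqref{conv} and \eqref{resp}, $\limsup_{\e\to0}|\kappa^\e-\kappa_*|\le C|\delta|$ for every small $\delta\ne0$. Thus $\kappa^\e\to\kappa_*$. Using \eqref{unif} again, $j^\e/\delta\to\kappa_*$ as $(\e,\delta)\to0$. It remains to note that $LJ/(T_--T_+)=L\ell j^\e/\delta$.
\end{proof}

\subsection{The profile near the heat baths}
\begin{proof}[Proof of Theorem \ref{thm3}]
We use the classical Mellin transform method for boundary singularities. The symbol of \eqref{EL} has determinant $(1-c_*^2)\xi^2$. The system is thus elliptic in the sense of Douglis and Nirenberg, and $\theta_*,b_*$ are smooth in $I$.

Let $\eta$ be smooth, with $\eta=1$ for $x\le1/2$ and $\eta=0$ for $x\ge3/4$. Put $f=\eta(\theta_*-1)$ and $h=\eta b_*$, and for $x>0$ define
\[
F_1=|D|^{8/5}f+c_*|D|h,\qquad F_2=c_*|D|f+|D|^{2/5}h .
\]
Away from the origin the kernel of $|D|^\alpha$ is a multiple of $|x|^{-1-\alpha}$. By \eqref{EL}, on $(0,1/2)$ the $F_i$ are given by these kernels applied to functions supported in $[1/2,\infty)$. Hence $F_i\in C^\infty([0,\infty))$, and $(x\pa_x)^nF_1=O(x^{-2})$ and $(x\pa_x)^nF_2=O(x^{-7/5})$ at infinity for all $n$.

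Write $\tilde f(z)=\int_0^\infty f(x)x^{-z-1}dx$. By integration by parts, $\tilde F_1(z-\frac85)$ and $\tilde F_2(z-1)$ extend meromorphically to $\operatorname{Re}z>-2/5$, and they decay faster than any power of $|\operatorname{Im}z|$ in vertical strips. Their poles are simple and lie among those of $\Gamma(\frac85-z)$ and $\Gamma(1-z)$, respectively.

The Fourier transform of $x_+^z$ gives, for $x>0$ and $-1<\operatorname{Re}z<\alpha$,
\[
|D|^\alpha x_+^z=\frac1\pi\,\Gamma(1+z)\Gamma(\alpha-z)\sin\pi\big(\tfrac\alpha2-z\big)\,x^{z-\alpha}.
\]
Both $f$ and $x^{3/5}h$ belong to $L^2(dx/x)$. We test the definitions of $F_1,F_2$ with functions in $C_c^\infty(0,\infty)$ and apply the Mellin-Plancherel formula. On $\operatorname{Re}z=0$ this yields
\begin{equation}\label{mellin}
\begin{pmatrix}\sin\pi(\frac45-z)&c_*\sin\pi(\frac{11}{10}-z)\\[2pt] c_*\sin\pi(\frac12-z)&\sin\pi(\frac45-z)\end{pmatrix}
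\begin{pmatrix}\Gamma(z+1)\tilde f(z)\\[2pt] \Gamma(z+\frac25)\tilde h(z-\frac35)\end{pmatrix}
=\pi\begin{pmatrix}\tilde F_1(z-\frac85)/\Gamma(\frac85-z)\\[2pt] \tilde F_2(z-1)/\Gamma(1-z)\end{pmatrix}.
\end{equation}
The right-hand side is holomorphic for $\operatorname{Re}z>-2/5$. The determinant of the matrix is
\[
(1-c_*^2)\big(\sin^2\pi(z-\tfrac45)+c_*^2\big).
\]
In the strip $0\le\operatorname{Re}z\le3/2$ it has only the simple zeros $4/5\pm i\tau$. So \eqref{mellin} continues $\tilde f(z)$ and $\tilde h(z-\frac35)$ to this strip, with at most these poles. By Stirling's formula the continuations decay rapidly as $|\operatorname{Im}z|\to\infty$. Shifting the line of Mellin inversion to $\operatorname{Re}z=3/2$ gives
\[
f=\operatorname{Re}(A_1x^{4/5+i\tau})+O(x^{3/2}),\qquad h=\operatorname{Re}(A_2x^{1/5+i\tau})+O(x^{9/10}),
\]
and the remainders obey the same bounds after applying any power of $x\pa_x$.

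Suppose that $A_1=0$. The residue at $4/5+i\tau$ of the vector in \eqref{mellin} lies in the kernel of the matrix, none of whose entries vanishes there. Hence $A_2=0$ as well. In a smooth dyadic partition, the pieces of $f'$ and $h'$ at $x\sim2^{-n}$ then have norms $O(2^{-n/5})$ in $H^{4/5}$ and $H^{1/5}$, respectively. By symmetry the same holds at $x=1$. Since $\theta_*$ and $b_*$ are now both continuous on $\R$, it follows that $(\theta_*',b_*')\in\cV_0$. For $\varphi,\psi\in C_c^\infty(I)$ we have
\[
\cE(\theta_*',b_*';\varphi,\psi)=-\cE(\theta_*,b_*;\varphi',\psi')=0 .
\]
By density $\cE(\theta_*',b_*')=0$, so $\theta_*'=0$. This contradicts $\theta_*(0)\ne\theta_*(1)$. Thus $A_1\ne0$, and the expansion is proved.

In particular $\theta_*\ge1+c$ on some interval $I'\subset I$, with $c>0$, and $\theta_*\le-c$ on $1-I'$. For small $\delta>0$, \eqref{resp} gives $\theta\ge1+\delta/2+c\delta/2$ on $I'$ and $\theta\le1-\delta/2-c\delta/2$ on $1-I'$. The uniform convergence of the local temperature in Theorem \ref{thm1} completes the proof.
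\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} P. Aceves-S\'anchez, C. Schmeiser, Fractional diffusion limit of a linear kinetic equation in a bounded domain, Kinet. Relat. Models 10 (2017).
\bibitem{BMP} N. Ben Abdallah, A. Mellet, M. Puel, Anomalous diffusion limit for kinetic equations with degenerate collision frequency, Math. Models Methods Appl. Sci. 21 (2011).
\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in: Mathematical Physics 2000, Imperial College Press, 2000.
\bibitem{BK} J. Bricmont, A. Kupiainen, Towards a derivation of Fourier's law for coupled anharmonic oscillators, Comm. Math. Phys. 274 (2007).
\bibitem{CMP} L. Cesbron, A. Mellet, M. Puel, Fractional diffusion limit of a kinetic equation with diffusive boundary conditions in a bounded interval, arXiv:2107.01011.
\bibitem{DV} F. De Vita, G. Dematteis, R. Mazzilli, D. Proment, Y. V. Lvov, M. Onorato, Anomalous conduction and second sound in the Fermi-Pasta-Ulam-Tsingou chain: wave-turbulence approach, arXiv:2203.08627.
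\bibitem{DSD} A. Dhar, K. Saito, B. Derrida, Exact solution of a L\'evy walk model for anomalous heat transport, Phys. Rev. E 87 (2013).
\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, Comm. Math. Phys. 323 (2013).
\bibitem{GLM} P. Germain, J. La, A. Menegaki, Stability of Rayleigh-Jeans equilibria in the kinetic FPU equation, arXiv:2409.01507.
\bibitem{GLM2} P. Germain, J. La, A. Menegaki, A review on the kinetic theory of oscillator chains, arXiv:2606.01358.
\bibitem{HM} S. Hittmeir, S. Merino-Aceituno, Kinetic derivation of fractional Stokes and Stokes-Fourier systems, arXiv:1408.6400.
\bibitem{IIKS} A. R. Its, A. G. Izergin, V. E. Korepin, N. A. Slavnov, Differential equations for quantum correlation functions, Internat. J. Modern Phys. B 4 (1990).
\bibitem{LLP} S. Lepri, R. Livi, A. Politi, Anomalous transport in the Fermi-Pasta-Ulam-Tsingou model: a review and open problems, arXiv:2602.15512.
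\bibitem{LMP} S. Lepri, C. Mej\'ia-Monasterio, A. Politi, A stochastic model of anomalous heat transport: analytical solution of the steady state, J. Phys. A 42 (2009).
\bibitem{LP} S. Lepri, A. Politi, Density profiles in open superdiffusive systems, Phys. Rev. E 83 (2011).
\bibitem{LS} J. Lukkarinen, H. Spohn, Anomalous energy transport in the FPU-$\beta$ chain, Comm. Pure Appl. Math. 61 (2008), 1753--1786; arXiv:0704.1607.
\bibitem{M} A. Mellet, Fractional diffusion limit for collisional kinetic equations: a moments method, Indiana Univ. Math. J. 59 (2010).
\bibitem{MM} A. Mellet, S. Merino-Aceituno, Anomalous energy transport in FPU-$\beta$ chain, J. Stat. Phys. 160 (2015).
\bibitem{MX} A. Menegaki, H. Xiang, The inhomogeneous kinetic FPUT equation near Rayleigh-Jeans equilibria, arXiv:2610.34636.
\bibitem{P} A. Pereverzev, Fermi-Pasta-Ulam $\beta$ lattice: Peierls equation and anomalous heat conductivity, Phys. Rev. E 68 (2003), 056124.
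\bibitem{RS} X. Ros-Oton, J. Serra, The Pohozaev identity for the fractional Laplacian, Arch. Ration. Mech. Anal. 213 (2014).
\bibitem{Sn} I. N. Sneddon, Mixed Boundary Value Problems in Potential Theory, North-Holland, 1966.
\bibitem{Wa} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.
\bibitem{Wi} M. L. Williams, The stresses around a fault or crack in dissimilar media, Bull. Seismol. Soc. Amer. 49 (1959).
\end{thebibliography}

\end{document}
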